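# Instance-optimal anisotropic meshes in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** An a posteriori error estimator assesses a computed solution, but does not show whether a much smaller, differently aligned mesh would be equally accurate. We settle this question in polygonal domains, up to an absolute constant. Given a computed solution with maximum-norm error at most $\eta$, we compute a lower bound on the size of every triangulation on which accuracy $\delta$ is attainable. We also compute a conforming triangulation whose size is within a constant factor of this bound, and which gives accuracy $3\delta+4\eta$. No condition is imposed on angles, aspect ratios or orientations, and the cost is polynomial. A version for the broken energy norm is given, as well as an instance-optimal solver for the Poisson equation. The main tool is a hierarchical partition of linear size, which also yields a polynomial-time constant-factor algorithm for the surface approximation problem of Agarwal and Suri.

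**Keywords** Anisotropic triangulation · Lower a posteriori estimate · Instance optimality · Surface approximation

**Mathematics Subject Classification** 65N50 · 65N15 · 65N30 · 68W25

## 1 Introduction

Anisotropic meshes are used because they can reach a given accuracy with far fewer elements than shape-regular meshes. This paper addresses two questions. How few elements are enough for a given solution, and can such a mesh be found?

A posteriori error analysis provides part of the answer. Upper error bounds on anisotropic meshes were obtained in [16], and, without matching functions, in [13, 14]. Kopteva [15] proved the corresponding lower bounds on partially structured meshes. All these bounds concern the error on the mesh at hand. In the first test of [15, §2.1], the mesh is refined in the wrong direction, and the error and the sharp estimator both remain almost unchanged. So an efficient estimator does not certify an efficient mesh.

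Optimality results usually concern a prescribed refinement family. For shape-regular bisection meshes, see [4, 5, 8] and the recent papers [10, 17]; for dyadic rectangles, see [9]. For triangles of arbitrary shape and orientation, metric-based constructions [6, 20] and greedy bisection [21] are optimal only asymptotically, and under smoothness or convexity assumptions; see the survey [7]. Such results do not cover the preasymptotic range, which is the relevant one for solutions with layers.

The non-asymptotic problem has been studied in computational geometry for finitely many data points. Let $N$ be the size of the smallest piecewise-linear surface that fits the data within a given tolerance. Agarwal and Suri [2] showed that a closely related problem is NP-hard, and computed a surface of size $O(N\log N)$ in polynomial time. Size $O(N)$ was obtained in [3], but in quasi-polynomial time. To our knowledge, a constant factor in polynomial time has remained open.

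Our main results are as follows.

- Any $N$ disjoint segments are resolved by a partition into at most $7N+1$ trapezoids, obtained by repeatedly splitting regions of bounded complexity (§3). This yields a polynomial-time constant-factor algorithm for the problem of [2] (§4).
- In the maximum norm, the optimal mesh size is bounded from below a posteriori, and this bound is attained, up to a constant, by a computable conforming mesh (§5). A similar result holds in the broken energy norm (§6).
- For the Poisson equation with piecewise-constant data, an instance-optimal mesh is computed from the data alone (§7).

Let $\Omega\subset\mathbb R^2$ be a bounded Lipschitz polygonal domain. Our model problem is

$$-\triangle u=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,\tag{1.1}$$

although the equation is used only in §7. For a triangulation $\mathcal T$, let $S^-(\mathcal T)$ be the space of functions that are affine on each element, and $S(\mathcal T)$ its continuous subspace. Set

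$$N_\infty(\delta):=\min\bigl\{\#\mathcal T:\ \|u-v\|_\infty\le\delta\ \text{ for some }v\in S^-(\mathcal T)\bigr\},\tag{1.2}$$

where the minimum is over **all** triangulations of $\Omega$. No piecewise-linear method, conforming or not, attains accuracy $\delta$ with fewer elements.

Suppose that an estimator certifies $\|u-u_h\|_\infty\le\eta$. From $u_h$, $\eta$ and $\delta$ we compute a number $N_-$, a triangulation $\mathcal T$ and a function $u_*\in S(\mathcal T)$ such that

$$N_-\le N_\infty(\delta),\qquad \#\mathcal T\le C_0N_-,\qquad \|u-u_*\|_\infty\le3\delta+4\eta.\tag{1.3}$$

Here $C_0$ is an absolute constant. The cost is polynomial in the size of the current mesh, and depends on its anisotropy only through a logarithm.

Three limitations should be stated. The results are two-dimensional. The polynomials bounding the cost have high degree, so the algorithms are not meant for implementation as they stand. Finally, in the energy norm the computed approximation is discontinuous.

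The paper is organized as follows. In §2 we explain why standard partitions lose a logarithmic factor. The new partition is constructed in §3 and turned into an algorithm in §4. The maximum norm, the energy norm and problem (1.1) are treated in §§5, 6 and 7, respectively.

*Notation.* We write $a\lesssim b$ if $a\le Cb$, and $a\simeq b$ if $a\lesssim b\lesssim a$. The constant is absolute, except in §7, where it may depend on $\Omega$. All triangulations are conforming. Points and segments count as convex polygons. Cost means the number of arithmetic operations and comparisons.

## 2 Straight cuts are not sufficient on anisotropic meshes

There are exponentially many triangulations, even on a fixed set of nodes. One can, however, optimize over partitions obtained by repeatedly splitting a region in two. If there are only polynomially many possible regions, dynamic programming finds the best such partition [2, 9]. The loss is the factor by which an optimal mesh must be refined to become a partition of this kind.

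**Remark 2.1 (Deficiency of straight cuts).** Any $N$ disjoint segments can be resolved by $O(N\log N)$ successive straight cuts [23]. The exact worst-case order is $N\log N/\log\log N$ [24, 25]. Hence straight cuts cannot give a refinement of linear size. Cuts with polylogarithmically many links, as in [1, 3], avoid this loss, but lead to quasi-polynomial cost.

**Remark 2.2 (Preview of the new approach).** We use nonconvex regions bounded by at most twelve lines. As in [23, 25], segments that reach the boundary of the current cell are treated first. Vertical rays are drawn from their tips. The new rule is that, of all rays arriving at another segment from one side, only the two outermost pass through. So each segment is crossed at most four times in the entire construction. The resulting cuts cannot be made one straight line at a time. However, every vertex is joined to the cell boundary by at most two straight links. Fundamental cycles, as in the planar separator theorem [18], then provide cuts of bounded complexity. For axis-parallel rectangles, cuts of bounded complexity were used in [22].

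## 3 Hierarchical partitions of linear size

### 3.1 Main result

Fix an axis-parallel rectangle $R_0$ and a finite set $\mathcal L$ of lines, including those along its sides. A *region* is a polygonal subset of $R_0$ of positive area, not necessarily connected, whose boundary lies on at most 12 lines of $\mathcal L$. A *cell* is a region of the form

$$\Delta=\{(x,y):\ x_1\le x<x_2,\ \ g_1(x)\le y<g_2(x)\}$$

with affine $g_1,g_2$. All regions, including $R_0$, are half-open in the same sense: a point $p$ belongs to a region if $p+(t^2,t)$ is in its interior for all small $t>0$.

A partition of a region is *hierarchical* if it is obtained by repeatedly splitting a region into two regions.

**Theorem 3.1.** *Let $N$ pairwise disjoint, closed, non-vertical segments, some of which may be points, lie in the interior of $R_0$. Suppose that distinct endpoints have distinct abscissae. Let $\mathcal L$ include the lines along the segments and the vertical lines through their endpoints.*

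*Then $R_0$ has a hierarchical partition into at most $7N+1$ cells whose interiors meet no segment. The top and the bottom of each cell lie on segments or on $\partial R_0$.*

### 3.2 Preliminary result

**Lemma 3.2.** *Let a cell $\Delta$ be divided into cells by a connected plane graph $H\supset\partial\Delta$ with edges on lines of $\mathcal L$. Suppose that $H$ contains a forest $\mathcal F$ which becomes a spanning tree when $\partial\Delta$ is contracted to a point. Suppose also that, for each vertex $a$, the path $\pi(a)$ in $\mathcal F$ from $a$ to $\partial\Delta$ lies on at most two lines. Then this partition of $\Delta$ is hierarchical.*

*Proof.* We add sets of edges modulo 2, ignoring the edges on $\partial\Delta$. For an edge $e$ with endpoints $a,b$, set

$$z(e):=e+\pi(a)+\pi(b).$$

This vanishes if $e$ is in $\mathcal F$ or on $\partial\Delta$. By planar duality, the remaining edges define a spanning tree on the faces of $H$ in $\Delta$. Root this tree at any face, and let $U(F)$ be the union of a face $F$ and its descendants.

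Fundamental cycles are dual to fundamental cuts. So, if $e$ separates $F$ from its parent, then $z(e)$ is the boundary of $U(F)$ inside $\Delta$. Including the sides of $\Delta$, the boundary of $U(F)$ lies on at most $1+4+4$ lines. Thus $U(F)$ is a region.

Let $e_1,\dots,e_r$ be the edges of $F$ leading to its children $F_1,\dots,F_r$. List them in their order along $\partial F$, starting after the parent edge if there is one. Set

$$V_i:=U(F_1)\cup\dots\cup U(F_i).$$

Let $\gamma_i$ be the arc of $\partial F$ from the start $a$ of $e_1$ to the end $b$ of $e_i$. Apart from $e_1,\dots,e_i$, it contains only edges with $z(e)=0$. The sets $U(F_j)$ are disjoint, so the boundary of $V_i$ inside $\Delta$ is

$$\sum_{j\le i}z(e_j)=\sum_{e\subset\gamma_i}z(e)=\gamma_i+\pi(a)+\pi(b).$$

As $F$ and $\Delta$ have four sides each, $\partial V_i$ lies on at most $4+4+4$ lines. So $V_i$ is a region.

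Now split $U(F)$ into $F$ and $V_r$. Then split $V_i$ into $V_{i-1}$ and $U(F_i)$, for $i=r,\dots,2$. Starting at the root, where $U(F)=\Delta$, this gives the required hierarchy. ∎

### 3.3 Proof of Theorem 3.1

The proof has three parts. In (i) we describe one subdivision step, in (ii) we show that it is hierarchical, and in (iii) we count the cells.

(i) In each current cell $\Delta$, every segment that meets the interior will be of one of two types.

- A *free segment* lies in the interior of $\Delta$.
- A *stub* is the part of a segment in $\bar\Delta$, when this part joins a vertical side of $\Delta$ to an endpoint in the interior. This endpoint is the *tip* of the stub.

Initially $\Delta=R_0$, and all segments are free. A cell whose interior meets no segment is final.

If $\Delta$ has free segments but no stubs, cut it by the vertical line through one of their endpoints. The parts of the segments met by this line become stubs in the two new cells.

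Otherwise, draw all stubs of $\Delta$. From each tip, draw one vertical ray upwards and one downwards. A ray always ends when it reaches a stub or $\partial\Delta$. At free segments we impose the following rule.

> Of the upward rays reaching a free segment, the leftmost and the rightmost pass through it, and all others end on it. The same applies to the downward rays.

This rule defines the rays by induction, because the relation "lies below on some vertical line" is acyclic for disjoint segments. Indeed, in a shortest cycle take the segment with the leftmost right endpoint. The vertical line through that endpoint meets both of its neighbours in the cycle, so the cycle can be shortened.

For each free segment reached by a ray, draw also its *core*, by which we mean its part between the leftmost and the rightmost points reached. Let $H$ be the graph formed by $\partial\Delta$, the stubs, the rays and the cores.

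The two rays from a tip form one vertical segment, which we call a *wall*. The cut made in a cell without stubs is also called a wall. Since the abscissae are distinct, the following hold.

- A wall ends in the relative interior of a stub, a core or a side of $\Delta$.
- A core ends in the relative interior of a wall.
- A stub ends in the relative interior of a wall or of a side of $\Delta$.

Hence no face of the connected graph $H$ has an angle greater than $\pi$, and all faces are convex. Non-vertical edges of different slopes do not meet, as the segments are disjoint. So each face is a cell, whose top and bottom lie on segments or on $\partial R_0$.

A free segment not reached by any ray is free in one of the new cells. For a segment that has been reached, the two parts outside the core meet no further rays. They become stubs in two different new cells. So the construction can be repeated. It terminates, since each step draws a wall through at least one new endpoint.

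(ii) A step in a cell without stubs is a single split. For the other steps, let $\mathcal F$ consist of all stubs and rays, omitting the last edge of each ray that ends on a stub or on $\partial\Delta$. Every vertex of $H$ lies on $\partial\Delta$, on a stub or on a ray. It is joined to $\partial\Delta$ in $\mathcal F$ by a unique path, which follows at most one ray and then one stub. By Lemma 3.2 the step is hierarchical. Hence so is the final partition.

(iii) Exactly one wall is drawn through each endpoint. A segment is crossed by walls only in the step in which it ceases to be free. After that step its core lies on cell boundaries, and rays end on its stubs. So each segment is crossed at most four times.

One final cell has its left side on $\partial R_0$. Every other cell has its left side on a wall. A wall that crosses $c$ segments carries the left sides of $c+1$ cells, or of $c+2$ cells if its own segment extends to the right. The number of cells is therefore at most $1+2N+N+4N$. ∎

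## 4 Selection of disjoint elements

### 4.1 Main result

**Theorem 4.1.** *Let $\mathcal C$ be a finite family of compact convex polygons with at most 12 sides. For each $C\in\mathcal C$, let $\mu_C$ be a finite signed measure concentrated on $C$.*

*For any $1\le N\le\#\mathcal C$, one can compute at most $24N$ pairwise disjoint sets $C_i\cap\Delta_i$, where $C_i\in\mathcal C$ and $\Delta_i$ is a cell, such that*

$$\sum_i\mu_{C_i}(\Delta_i)\ \ge\ \sum_{C\in\mathcal D}\mu_C(C)\tag{4.1}$$

*for every family $\mathcal D\subset\mathcal C$ of at most $N$ pairwise disjoint polygons. The cost, and the number of evaluations of $\mu_C(\Delta)$, are polynomial in $\#\mathcal C$.*

*Proof.* (i) Choose the axes so that distinct corners of the polygons have distinct abscissae, and let $R_0$ contain all polygons in its interior. The *spine* of a polygon is the segment joining its leftmost and rightmost points. Let $\mathcal L$ consist of the lines along the spines and the sides of $R_0$, and the vertical lines through the endpoints of the spines. A region is a union of faces of an arrangement of at most 12 lines. So there are $O((\#\mathcal C)^{12})$ regions.

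Define the *admissible collections* of a region $R$ recursively.

- The empty collection is admissible.
- If $R$ is a cell, the intersections of $R$ with up to three pairwise disjoint members of $\mathcal C$ form an admissible collection.
- If $R$ is split into regions $R_1$ and $R_2$, the union of admissible collections of $R_1$ and $R_2$ is admissible.

The sets in an admissible collection are pairwise disjoint. Its *value* is the left-hand side of (4.1).

Let $W(R,j)$ be the largest value of an admissible collection of $R$ with at most $j$ sets. It is the maximum of the values given by the first two rules, and of $W(R_1,i)+W(R_2,j-i)$ over all splits and all $0\le i\le j$. Processing the regions in order of increasing area, we compute $W(R_0,24N)$, and a collection attaining it, at polynomial cost.

(ii) Given $\mathcal D$, apply Theorem 3.1 to its spines. We claim that each resulting cell $\Delta$ meets at most three members of $\mathcal D$.

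At most two members have spines carrying the top or the bottom of $\Delta$. Suppose that another member $C$ contains a point $p\in\Delta$. The vertical segment from $p$ to the spine of $C$ lies in $C$, so it meets neither the top nor the bottom. Hence this spine meets $\Delta$, but not its interior. Its right endpoint is therefore on the left side of $\Delta$. Only one spine can have this property, which proves the claim.

So the nonempty sets $C\cap\Delta$ with $C\in\mathcal D$ form an admissible collection of at most $3(7N+1)\le24N$ sets. By additivity, its value is the right-hand side of (4.1). ∎

### 4.2 Candidate polygons

For a finite point set $P$, let $\mathcal C(P)$ consist of

- the points of $P$ and the segments joining them;
- the nonempty bounded intersections of at most 12 closed half-planes, each bounded by a line through two points of $P$.

The size of this family is polynomial in $\#P$. The next lemma is a version of the reduction to canonical shapes in [2].

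**Lemma 4.2.** *(i) Let a bounded set $D$ be the intersection of $k$ half-planes, each open or closed, and let $P\cap D\ne\emptyset$. Then there is a compact convex polygon $C$ with $P\cap D\subset C\subset D$. It is a point of $P$, a segment joining two such points, or an intersection of at most $2k$ half-planes of the above type.*

*(ii) Let a triangulation $\mathcal T$ cover $P$. Then $P$ is covered by at most $\#\mathcal T$ pairwise disjoint members of $\mathcal C(P)$, each contained in an element of $\mathcal T$.*

*Proof.* (i) Let $K$ be the convex hull of $P\cap D$. If $K$ has no interior, take $C=K$. Otherwise, for each of the $k$ half-planes, take a corner of $K$ nearest to its boundary line. The cone at this corner spanned by the two adjacent sides contains $K$ and lies in the half-plane. Let $C$ be the intersection of these cones.

(ii) Order the closed elements, and remove from each the edges and nodes that it shares with earlier ones. The resulting sets are pairwise disjoint and cover $P$. Each is an intersection of at most six half-planes. Now apply (i). ∎

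**Corollary 4.3 (Surface approximation).** *Let values $z_p$ be given on a finite set $P\subset\mathbb R^2$, and let $\delta\ge0$. Let $N_*$ be the least size of a triangulation covering $P$ that carries a piecewise-linear function $v$ with $|v(p)-z_p|\le\delta$ for all $p\in P$. A continuous function with this property, on $O(N_*)$ triangles, can be computed at a cost polynomial in $\#P$.*

*Proof.* Let $\mathcal C$ consist of those $C\in\mathcal C(P)$ for which some affine function $g_C$ fits the data in $C$ within $\delta$. This is tested by linear programming. Let $\mu_C$ count the points of $P\cap C$.

Take the least $N$ for which Theorem 4.1 returns the value $\#P$. Then $N\le N_*$ by Lemma 4.2(ii). The returned sets are disjoint, so they cover $P$. Discard those containing no point of $P$. By Lemma 4.2(i), shrink the others to disjoint compact polygons with at most 32 sides that still cover $P$.

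Triangulate a large triangle containing these polygons, keeping their sides as edges. At the corners of each polygon prescribe the values of the corresponding $g_C$, and at the three outer corners prescribe zero. ∎

## 5 Instance optimality in the maximum norm

### 5.1 Main result

**Theorem 5.1.** *Let $u\in C(\bar\Omega)$, and let $\mathcal M$ be any triangulation of $\Omega$ with $n$ elements. Suppose that $u_h\in S(\mathcal M)$ satisfies $\|u-u_h\|_\infty\le\eta$.*

*For any $\delta>0$, one can compute from $u_h$, $\eta$ and $\delta$ a number $N_-$ and a triangulation $\mathcal T$ such that (1.3) holds, with $u_*$ the Lagrange interpolant of $u_h$ on $\mathcal T$. The constant $C_0$ is absolute. The cost is polynomial in $n$ and*

$$\ell_h:=\ln\bigl(2+\delta^{-1}\|\nabla u_h\|_\infty\operatorname{diam}\Omega\bigr).$$

Note that $u_*$ inherits homogeneous boundary conditions from $u_h$.

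Theorem 5.1 does not follow from Corollary 4.3 by sampling. A thin element may pass between the sample points and yet cross many features of $u_h$. Lemmas 5.2 and 5.3 deal with this difficulty.

**Remark 5.1 (Adaptive algorithm).** Use any convergent method until its estimator gives $\eta\le\delta/4$. Then remesh by Theorem 5.1, halve $\delta$, and repeat. Each remeshed solution has error at most $4\delta$. Any mesh that is smaller by a factor greater than $C_0$ has best approximation error above $\delta$. So Theorem 5.1 provides, for all triangulations, the coarsening step that [4, 5] provide for bisection meshes.

We return an interpolant deliberately. On anisotropic meshes, the Galerkin solution may be much less accurate pointwise than the interpolant [12].

**Remark 5.2 (Singular perturbation case).** The theorem applies without change to $-\varepsilon^2\triangle u+f(x,y,u)=0$, with $\eta$ taken, for example, from [13]. The constants in (1.3) do not depend on $\varepsilon$. Apart from $n$, the layer width affects the cost only through $\ell_h$.

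### 5.2 Preliminary results

Set $\tau:=\delta+\eta$ and $\Lambda:=\|\nabla u_h\|_\infty$. We may assume $\Lambda>0$. Call a convex set $C\subset\bar\Omega$ *$\tau$-good* if $|u_h-g|\le\tau$ on $C$ for some affine function $g$.

Let

$$k:=8n,\qquad\rho:=\frac{\tau}{16n\Lambda},\qquad t_i:=\frac{\rho\,(1+k^{-1})^i}{\operatorname{diam}\Omega}\quad(i\ge0).$$

Let $P$ consist of the nodes of $\mathcal M$ and the points $z+t_i(z'-z)$ with $t_i<1$, for all edges $zz'$ taken in both directions. Then $\#P$ is polynomial in $n$ and $\ell_h$. If a segment $c$ lies in an edge with endpoint $z$, and $c\cap P=\emptyset$, then

$$|c|\le\rho\qquad\text{or}\qquad|c|\le k^{-1}\operatorname{dist}(z,c).\tag{5.1}$$

**Definition.** A *corridor* is a convex quadrilateral in $\bar\Omega$ with two opposite sides $A,B$, joined by pairwise disjoint segments $a_jb_j$, $j=0,\dots,r$, such that

- the first and the last of these segments are the other two sides;
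- each segment lies in an edge of $\mathcal M$ and contains no point of $P$;
- each piece between two consecutive segments lies in an element of $\mathcal M$.

By convexity, different pieces lie in different elements, so $r\le n$.

**Lemma 5.2.** *If the side $A$ of a corridor is $\tau'$-good, with $\tau'\ge\tau$, then the corridor is $\frac54\tau'$-good.*

*Proof.* Let $A$ lie on the $x$-axis, with the corridor above it. The ordinates $y_j>0$ of the points $b_j\in B$ are monotone in $j$. Number the segments so that $y_{j+1}\le y_j$.

Let $g$ be the best uniform affine approximation of $u_h$ on $A$. By the alternation theorem its slope is a difference quotient of $u_h$, so $|\partial_xg|\le\Lambda$. Extend $g$ affinely to the plane so that $w:=u_h-g$ satisfies $w(b_0)=w(a_0)$. Set

$$c_j:=b_j-a_j,\qquad d_j:=w(b_j)-w(a_j).$$

For each $j<r$, we can write

$$c_{j+1}=\alpha c_j+\beta(a_{j+1}-a_j),\qquad\alpha=y_{j+1}/y_j\in(0,1].\tag{5.2}$$

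As $w$ is affine on the piece between these two segments,

$$d_{j+1}=\alpha d_j+\psi,\qquad\psi:=\beta\,[w(a_{j+1})-w(a_j)].\tag{5.3}$$

The two segments lie on different edges of one element. Let $z$ be the common node of these edges. Taking the cross product of (5.2) with $c_j$, and then with $c_{j+1}$, gives

$$|\beta|=\frac{|c_{j+1}|}{|a_{j+1}-z|}=\alpha\,\frac{|c_j|}{|a_j-z|}.$$

If either segment satisfies the second bound in (5.1), then $|\beta|\le k^{-1}$, so $|\psi|\le2\tau'/k$. Otherwise both have length at most $\rho$. Then (5.2) gives $|\beta|\,|a_{j+1}-a_j|\le2\rho$, so $|\psi|\le4\Lambda\rho$.

In both cases $|\psi|\le\tau'/(4n)$. Since $d_0=0$, (5.3) yields $|d_j|\le\tau'/4$ for all $j$. So $|w|\le\frac54\tau'$ at the corners of every piece, and hence in the whole corridor. ∎

**Lemma 5.3.** *Let $P$ be covered by $m$ pairwise disjoint, compact, $\tau$-good polygons $C_i$, each having at most 32 sides and containing a point of $P$. Let $\Omega$ have $m_\Omega$ corners. Then one can compute, at polynomial cost, a triangulation $\mathcal T$ of $\Omega$ whose Lagrange interpolation operator $I_{\mathcal T}$ satisfies*

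$$\|u_h-I_{\mathcal T}u_h\|_\infty\le3\tau,\qquad\#\mathcal T\lesssim m+m_\Omega.$$

*Proof.* (i) Enlarge each $C_i$ to its Minkowski sum $D_i$ with a small generic triangle that has the origin in its interior. We can ensure that

- the polygons $D_i$ are disjoint, have at most 35 sides, and their interiors cover $P$;
- no corner of any $D_i$ lies on an edge of $\mathcal M$;
- on $D_i\cap\bar\Omega$, the function $u_h$ is within $\tau':=\frac65\tau$ of an affine function;
- $D_i$ meets a side of $\Omega$ only if $C_i$ does.

A *chord* is the closure of a component of $e\setminus\bigcup_iD_i$, where $e$ is an edge of $\mathcal M$. Chords contain no point of $P$, and in particular no node, so they are pairwise disjoint. By convexity, each chord joins two different polygons. If $m=1$, there are no chords, and it suffices to triangulate $\Omega$. So let $m\ge2$.

There are $O(m+m_\Omega)$ chords on $\partial\Omega$. Indeed, $C_i\subset\bar\Omega$, so if $C_i$ meets a side of $\Omega$, the intersection contains a corner of $C_i$ or of $\Omega$. There are thus $O(m+m_\Omega)$ such intersections, and each produces at most two chord endpoints.

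(ii) Contract each $D_i$ to a point. The chords then form a connected plane multigraph with $m$ vertices and no loops. Each face lies either outside $\Omega$ or in one element of $\mathcal M$; in the latter case we call it a *gap*. Every face has degree at least 2, and Euler's formula gives

$$\sum_F(\deg F-2)=2m-4.$$

Hence the faces of degree at least 3 have total degree at most $6m$.

Call a gap *plain* if it has degree 2 and its boundary contains no corner of any $D_i$. A plain gap is a convex quadrilateral, bounded by two chords and by parts of two polygon sides. At most $35m$ gaps of degree 2 are not plain.

Keep the chords that lie on $\partial\Omega$ or border a gap that is not plain. There are $O(m+m_\Omega)$ of these. Delete all other chords.

A deleted chord separates two plain gaps, and the polygon sides continue straight through both of its endpoints. So the plain gaps merge into chains, each running between one side of a polygon $D_i$ and one side of a polygon $D_j$. The union of a chain is a quadrilateral with all angles less than $\pi$. It is therefore a corridor, and its side on $\partial D_i$ is $\tau'$-good.

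(iii) The boundary $\partial\Omega$, the sets $\partial D_i\cap\bar\Omega$ and the kept chords form a plane graph with $O(m+m_\Omega)$ vertices. Complete it to a triangulation $\mathcal T$ without adding vertices.

Each element of $\mathcal T$ lies in some $D_i$, in an element of $\mathcal M$, or in a corridor. By Lemma 5.2, each element is $\frac54\tau'$-good. Lagrange interpolation reproduces affine functions and has norm 1 in the maximum norm. So its error is at most $2\cdot\frac54\tau'=3\tau$. ∎

### 5.3 Proof of Theorem 5.1

Let $\mathcal C$ consist of the $\tau$-good members of $\mathcal C(P)$. For $C\subset\bar\Omega$, goodness is tested by a linear program in three variables, with constraints at the corners of the sets $C\cap T$, $T\in\mathcal M$. Let $\mu_C$ count the points of $P\cap C$. Take the least $N$ for which Theorem 4.1 returns the value $\#P$, and set

$$N_-:=\max\{N,\ m_\Omega/3\}.$$

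Consider a triangulation attaining the minimum in (1.2). Since $\|u-u_h\|_\infty\le\eta$, its elements are $\tau$-good, and so are their convex subsets. Lemma 4.2(ii) and (4.1) give $N\le N_\infty(\delta)$. Every corner of $\Omega$ is a node of this triangulation, so $m_\Omega\le3N_\infty(\delta)$. Hence $N_-\le N_\infty(\delta)$.

The at most $24N$ returned sets are disjoint and $\tau$-good, and they cover $P$. Shrink them as in the proof of Corollary 4.3, and apply Lemma 5.3. This gives $\#\mathcal T\lesssim N+m_\Omega\lesssim N_-$ and

$$\|u-I_{\mathcal T}u_h\|_\infty\le\eta+3\tau=3\delta+4\eta.\qquad∎$$

## 6 Instance optimality in the broken energy norm

For $\varepsilon>0$ and $\kappa\ge0$, set

$$\mathfrak e(v):=\varepsilon^2|\nabla v|^2+\kappa v^2,\qquad\|v\|_E^2:=\int_\Omega\mathfrak e(v),$$

with gradients taken elementwise. The choice $\varepsilon=1$, $\kappa=0$ gives the norm used in [15]. For $u\in H^1(\Omega)$, define $N_E(\delta)$ as in (1.2), with $\|\cdot\|_E$ in place of $\|\cdot\|_\infty$.

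**Theorem 6.1.** *Let $\mathcal M$ be any triangulation with $n$ elements, and let $u_h\in S(\mathcal M)$ satisfy $\|u-u_h\|_E\le\eta$, where $\eta>0$. For any $\delta>0$, one can compute a number $N_-$, a triangulation $\mathcal T$ and a function $u_*\in S^-(\mathcal T)$ such that*

$$N_-\le N_E(\delta),\qquad\#\mathcal T\lesssim N_-,\qquad\|u-u_*\|_E\le\delta+3\eta.$$

*The cost is polynomial in $n$ and $\|u_h\|_E/\eta$, independently of $\varepsilon$, $\kappa$ and the geometry of $\mathcal M$.*

*Proof.* (i) Divide each element of $\mathcal M$ uniformly into $k^2$ triangles, and let $P$ be the set of all resulting nodes. Let $K$ be a convex set with no point of $P$ in its interior.

Map an element $T\in\mathcal M$ to a unit equilateral triangle. The image of $K\cap T$ has inradius $\lesssim k^{-1}$ and bounded perimeter. So $|K\cap T|\lesssim k^{-1}|T|$. Also, the maximum of $\mathfrak e(u_h)$ on $T$ is at most a constant times its mean. Hence

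$$\int_{K\cap\Omega}\mathfrak e(u_h)\lesssim k^{-1}\|u_h\|_E^2.\tag{6.1}$$

Choose $k\simeq1+n\|u_h\|_E^2/\eta^2$ so that the left-hand side of (6.1) is at most $\eta^2/(6n)$.

Let $\mathcal C$ consist of the members of $\mathcal C(P)$ that lie in $\bar\Omega$ and have positive area. For $C\in\mathcal C$, let the affine function $g_C$ minimize $\int_C\mathfrak e(u_h-g_C)$, and set

$$\mu_C(X):=\int_{X\cap C}\bigl[\mathfrak e(u_h)-\mathfrak e(u_h-g_C)\bigr].$$

If $w=g_{C_i}$ on disjoint sets $X_i\subset C_i$, and $w=0$ elsewhere, then

$$\|u_h-w\|_E^2=\|u_h\|_E^2-\sum_i\mu_{C_i}(X_i).\tag{6.2}$$

(ii) There is a triangulation $\mathcal T^*$ with at most $\min\{n,N_E(\delta)\}$ elements on which $u_h$ can be approximated within $\delta+\eta$. Indeed, take the smaller of $\mathcal M$ and an optimal triangulation for $u$.

Apply Lemma 4.2(i) to the interior of each $T\in\mathcal T^*$ that meets $P$, and keep the resulting polygons of positive area. They are disjoint members of $\mathcal C$. Up to a null set, the uncovered part of each $T$ is a union of at most six convex sets to which (6.1) applies. So the uncovered parts carry energy at most $\eta^2$ in total. For this family of polygons, therefore,

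$$\|u_h-w\|_E^2\le(\delta+\eta)^2+\eta^2.\tag{6.3}$$

(iii) Take the least $N$ for which the sets returned by Theorem 4.1 give a function $w$ satisfying (6.3). By (4.1), (6.2) and part (ii), $N\le N_E(\delta)$. Set $N_-:=\max\{N,m_\Omega/3\}$ and $u_*:=w$.

Triangulate $\Omega$ so that the boundaries of the returned sets consist of edges, using only their corners and those of $\Omega$ as nodes. Then $\#\mathcal T\lesssim N_-$. Finally, (6.3) gives $\|u-u_*\|_E\le\eta+(\delta+2\eta)$. ∎

**Remark 6.1.** The lower bound $N_-$ applies, in particular, to conforming Galerkin solutions on all meshes. We do not claim that a conforming function attains it in the energy norm.

## 7 An instance-optimal solver for the Poisson equation

### 7.1 Main result

It remains to compute a sufficiently accurate $u_h$ without passing through a very large mesh. In general, shape-regular meshes are unsuitable here, as their size may grow algebraically with the anisotropy of the data.

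**Theorem 7.1.** *Let $u$ solve (1.1), where $f$ is piecewise constant on an arbitrary triangulation $\mathcal T_f$ with $n_f$ elements. Let the nodes of $\mathcal T_f$ have rational coordinates of binary length at most $L$.*

*For any $\delta>0$, one can compute a triangulation $\mathcal T$ and a function $u_*\in S(\mathcal T)\cap H_0^1(\Omega)$ such that*

$$\|u-u_*\|_\infty\le4\delta,\qquad\#\mathcal T\le C_0N_\infty(\delta).$$

*For fixed $\Omega$, the cost is polynomial in $n_f$, $L$, $N_\infty(\delta)$ and $\ln(2+\|f\|_\infty/\delta)$.*

By scaling, we assume below that $\|f\|_\infty=1$.

### 7.2 Preliminary result

The following lemma is a partition of unity argument in the style of [19].

**Lemma 7.2.** *For any $\xi>0$, there are an integer $q\simeq\ln(2+n_f/\xi)$ and a triangulation $\mathcal T_1$, computable at a cost polynomial in $n_f$ and $q$, with the following properties.*

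*(a) Some continuous piecewise polynomial $\tilde u$ of degree $q+1$ on $\mathcal T_1$ satisfies $\|u-\tilde u\|_\infty\le\xi$.*

*(b) At any point, a value $\hat u$ with $|u-\hat u|\le\xi$ can be computed at a cost polynomial in $n_f$ and $q$.*

*Proof.* Elliptic regularity in polygons gives $\|u\|_{H^{3/2}(\Omega)}\lesssim\|f\|_{L_2(\Omega)}$ [11]. Hence $u$ is bounded in $C^{1/2}(\bar\Omega)$, and $\nabla u$ is bounded in $L_4(\Omega)$.

(i) Let $\mathcal Z$ be the set of nodes of $\mathcal T_f$; it includes the corners of $\Omega$. Fix a small $c=c(\Omega)>0$ such that, for any $z\in\bar\Omega\setminus\mathcal Z$, the disc $D_z$ with centre $z$ and radius $4c\operatorname{dist}(z,\mathcal Z)$ avoids $\mathcal Z$ and meets at most one side of $\Omega$.

Let $q\ge2$. Refine a fixed initial triangulation by newest vertex bisection until each element satisfies

$$\operatorname{diam}T\le\max\{2^{-q},\ c\operatorname{dist}(T,\mathcal Z)\}.$$

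Only $O(n_f)$ elements are marked in each of $O(q)$ generations. Restoring conformity increases their total number by at most a constant factor [4]. So the resulting shape-regular mesh $\mathcal T_0$ has $O(n_fq)$ elements. Let $\mathcal T_1$ triangulate the overlay of $\mathcal T_0$ and $\mathcal T_f$, without further vertices.

(ii) Let $\varphi_z$ be the hat function at a node $z$ of $\mathcal T_0$. We define a local approximation $p_z$ of $u$ on its support.

Suppose first that $c\operatorname{dist}(z,\mathcal Z)\ge2^{-q}$. Then the support of $\varphi_z$ lies in the disc concentric with $D_z$ of one quarter of its radius. If $D_z$ meets $\partial\Omega$, extend $u$ and $f$ to $D_z$ by odd reflection. Now $f$ jumps in $D_z$ only across $O(n_f)$ disjoint chords $S$. With $d_S$ the signed distance to the line along $S$, we have

$$f=f_0+\sum_SJ_S\,\mathbf 1_{\{d_S>0\}},\qquad|J_S|\le2.$$

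Therefore the function

$$u+\tfrac14f_0\,|\cdot-z|^2+\tfrac12\sum_SJ_S\,(d_S)_+^2$$

is harmonic in $D_z$ and is bounded by $Cn_f$. Replace it by its Taylor polynomial of degree $q$, and subtract the explicit terms again. This defines $p_z$, which is piecewise polynomial on $\mathcal T_1$. If $z\in\partial\Omega$, take its odd part with respect to the boundary. By the interior estimates for harmonic functions,

$$\|\varphi_z(u-p_z)\|_\infty+\|\nabla(\varphi_z(u-p_z))\|_{L_2}\lesssim n_f\,2^{-q}.$$

For the remaining nodes, the support has diameter $\lesssim2^{-q}$, and we set $p_z:=u(z)$. By the regularity of $u$, the same quantity is then $\lesssim2^{-q/2}$.

The function $\tilde u:=\sum_z\varphi_zp_z$ vanishes on $\partial\Omega$ and satisfies

$$\|u-\tilde u\|_\infty+\|\nabla(u-\tilde u)\|_{L_2}\lesssim\xi_0:=n_f^{3/2}q^{1/2}2^{-q/2}.$$

(iii) Compute the Galerkin solution $U$ of degree $q+1$ on $\mathcal T_1$. By its best approximation property and the Poincaré inequality, $\|u-U\|_{L_2}\lesssim\xi_0$.

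Extend $u$ and $U$ by zero. At a point of $\Omega$, let $\hat u$ be the mean of $U$ over a square of side $s\simeq\xi_0^{2/3}$ centred there. On $\partial\Omega$, set $\hat u:=0$. Then

$$|u-\hat u|\lesssim s^{1/2}+s^{-1}\xi_0\lesssim\xi_0^{1/3}.$$

A sufficiently large $q\simeq\ln(2+n_f/\xi)$ gives both assertions. ∎

### 7.3 Proof of Theorem 7.1

Apply Lemma 7.2 with $\xi=\delta/100$. Divide each element of $\mathcal T_1$ uniformly into $k^2$ triangles. Denote this mesh by $\mathcal M_k$ and its Lagrange interpolation operator by $I_k$, and set $u_k:=I_k\hat u$.

We shall use Markov's inequality: on a unit equilateral triangle, $\|\nabla p\|_\infty\lesssim q^2\|p\|_\infty$ for all polynomials $p$ of degree at most $q+1$.

(i) *An error estimator.* By Markov's inequality, there is an integer $J\simeq q^2$ such that any such polynomial, on any triangle, is bounded by twice its largest modulus at the nodes of the uniform subdivision into $J^2$ triangles. Set

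$$\eta_k:=2\max|\hat u-u_k|+5\xi,$$

with the maximum over the nodes of $\mathcal M_{kJ}$. Applying the preceding bound to $\tilde u-u_k$, and using Lemma 7.2, we get

$$\|u-u_k\|_\infty\le\eta_k\le2\|\tilde u-I_k\tilde u\|_\infty+13\xi.\tag{7.1}$$

Compute $\eta_k$ for $k=1,2,4,\dots$, and stop when $\eta_k\le\delta/4$.

(ii) *Termination.* We claim that this happens for some $k\lesssim q^2N$, where $N:=N_\infty(\delta)$.

Map an element of $\mathcal T_1$ to a unit equilateral triangle. In these coordinates, let $M$ be the maximum of $|\partial_e^2\tilde u|$ over all points and all unit vectors $e$. By Markov's inequality, the triangle contains a segment of length $\gtrsim q^{-2}$, in a maximizing direction $e$, on which $\partial_e^2\tilde u$ has constant sign and modulus at least $M/2$.

One of the $N$ elements of an optimal triangulation contains a part of this segment of length $\gtrsim q^{-2}N^{-1}$. On that part, $\tilde u$ is within $2\delta$ of an affine function. Taking a second difference gives $M\lesssim\delta q^4N^2$. Hence

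$$\|\tilde u-I_k\tilde u\|_\infty\lesssim\delta\,q^4N^2k^{-2},$$

and the claim follows from (7.1).

(iii) *Remeshing.* Apply Theorem 5.1 with $u_h=u_k$ and $\eta=\delta/4$. This gives the stated error and mesh size.

The size of $\mathcal M_k$ is polynomial in $n_f$, $q$ and $N$. The nodes of $\mathcal T_1$ are nodes of $\mathcal T_0$ or $\mathcal T_f$, or intersections of their edges, so their coordinates have binary length $O(q+L)$. The altitudes in $\mathcal M_k$ are therefore at least $k^{-1}2^{-C(q+L)}$. Hence $\ell_h\lesssim q+L+\ln k$, and the cost bound follows. ∎

## 8 Conclusion

In two dimensions, the size of the best anisotropic mesh can be bounded from below a posteriori. In the maximum norm and in the broken energy norm, this bound is attained up to an absolute constant, at polynomial cost and without any assumption on the competing meshes. The underlying fact is that every family of disjoint segments admits a hierarchical partition of linear size, once nonconvex regions of bounded complexity are allowed. Algorithms of nearly linear cost, conforming approximations in the energy norm, and the three-dimensional case are not covered by these results.
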